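\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exas}[equation]{Examples}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\red}{/\!\!/}
\newcommand{\pf}{\noindent{\sl Proof:} }
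\newcommand{\tri}{\hfill$\triangle$}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Vect}{Vect}

\title[Fields of moduli and Morita classes]{Fields of moduli and Morita classes of fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a unitary fusion category $\cD$ such that no fusion category Morita
equivalent to $\cD$ has a form, split or not, over a cyclotomic field or over a CM field.
More precisely, the field of moduli of each category in this Morita class contains the
splitting field of $x^4-3x^2-3$. Thus the cyclotomicity question of Etingof, Nikshych and
Ostrik has a negative answer even if one allows non-split forms and Morita equivalence.
A Galois conjugate of $\cD$ is a spherical fusion category whose Morita class contains no
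Hermitian category, and in fact no category equivalent to the complex conjugate of its
own opposite.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

\subsection{Summary of results}

The familiar numerical invariants of a complex fusion category, such as the dimensions
of its objects, lie in cyclotomic fields. Etingof, Nikshych and Ostrik \cite[\S 2]{ENO1}
asked whether the category itself can be defined over such a field. Morrison and Snyder
\cite{MS} showed that it cannot, if the form is required to be {\em split}, i.e., if each simple
object has to be defined over the field. Their examples are even parts of the Haagerup and
extended Haagerup subfactors. The planar algebras of these subfactors are defined over
cyclotomic fields, so the examples do have non-split cyclotomic forms. The larger field is
needed only to tell certain simple objects apart.

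This leaves the question open for arbitrary forms, and all the more if one may replace the
category by a Morita equivalent one. We answer it in both senses.

Any field over which a fusion category $\cC$ has a form contains the {\em field of moduli}
$\Q(\cC)$, the fixed field of those $\sigma\in\Aut(\C)$ for which the conjugate category
$\cC^\sigma$ is equivalent to $\cC$. Let $K$ be the splitting field of $x^4-3x^2-3$. Its Galois
group is dihedral of order $8$, and it is not contained in any CM field. Theorem
\ref{thm:main} provides a unitary fusion category $\cD$ such that
\begin{equation}\label{eq:intro}
K\subset \Q(\cC) \quad\text{for every $\cC$ Morita equivalent to $\cD$.}
\end{equation}
In particular, the Galois action on equivalence classes of fusion categories is not abelian,
and complex conjugation is not central in its image.

\subsection{Two orientations of a group of order three}

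By an {\em orientation} of a cyclic group we mean a choice of generator. The construction
brings together two groups of order $3$, each of which has a preferred orientation.

The first is the group of invertible objects of Izumi's near-group category $\cN$ of rank
$4$. Its two generators are distinguished by a $6j$-symbol involving $\sqrt d$, where
$d=(3+\sqrt{21})/2$. A Galois automorphism which fixes all roots of unity and changes the
sign of $\sqrt d$ reverses this orientation. The second is the group of characters of
$G=\Aut(SL_2(\mathbb F_8))$. Since $G$ has no outer automorphisms, it is oriented by a choice
of a cube root of unity.

We build a modular category $\cZ(G)$ in which these two groups appear as the quotient and
the subgroup of a cyclic group of order $9$. Raising to the third power identifies them, so the
two orientations can be compared. Every Lagrangian algebra in $\cZ(G)$ determines a copy of
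$\cN$, and hence a result of this comparison. This is the reason why \eqref{eq:intro} holds
throughout a Morita class.

\subsection{Hermitian structures}

A {\em Hermitian structure} on a fusion category is an adjoint operation $f\mapsto f^\dagger$
compatible with the tensor product, with no positivity assumed, cf.\ \cite[Ch.\ II, \S 5]{Tu}.
Standard non-unitary examples, such as the Yang--Lee category, have one, and it is natural to ask
whether every spherical fusion category does, at least after a Morita equivalence.
Theorem \ref{thm:refl} shows that this fails even if $\dagger$ is allowed to permute the simple
objects and is not required to be involutive. Namely, $\cD$ has a Galois conjugate $\cD^\tau$
such that
\begin{equation}
\overline{\cC}\not\simeq \cC^{\rm op} \quad\text{for every $\cC$ Morita equivalent to $\cD^\tau$.}
\end{equation}
Here the bar is complex conjugation, and ``op'' reverses the morphisms.

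\subsection{Earlier work and open questions}

The closest earlier work is \cite{MS}. The method of detecting a non-cyclotomic field by a scalar
attached to labelled simple objects is taken from there. Forms of tensor categories are
studied in general in \cite{EG}. The category $\cN$ and the description of its center are due to
Izumi \cite{Iz1,Iz2}, see also Evans and Gannon \cite{EvG}. The square root of $d$ is already
visible in Izumi's formulas. What is new here is an obstruction which survives both
relabelling of objects and Morita equivalence.

Finite groups with few automorphisms were used by Davydov \cite{Da} to obtain modular
categories without charge conjugation, and by Mignard and Schauenburg \cite{MiS} to
distinguish Galois conjugate categories with the same modular data. Our group $G$ plays a
similar role.

Godfard \cite{Go} constructed polarized Hodge structures on the conformal blocks of modular
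categories. His result applies to the center of $\cD^\tau$, so Theorem \ref{thm:refl} shows
that Hermitian forms on conformal blocks need not come from a Hermitian fusion category with
the given center.

Our construction yields only the one non-abelian field $K$. We do not determine which
number fields are fields of moduli, nor whether non-solvable Galois groups occur. We also
prove nothing about fields of moduli of braided or of integral fusion categories.

\subsection{Plan of the paper}

Notation is fixed in Section \ref{sec:notation}. In Section \ref{sec:N} we study the Galois
action on $\cN$ and classify the Lagrangian algebras in its center. Section \ref{sec:Z}
contains the construction of $\cZ(G)$. The inclusion \eqref{eq:intro} is proved in Section
\ref{sec:moduli}, and the application to Hermitian structures in Section \ref{sec:refl}.
The Appendix states the facts about \'etale algebras that we use and proves a general descent
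statement for Lagrangian algebras.

\section{Notation and conventions}\label{sec:notation}

\begin{itemize}
\item Fusion categories are over $\C$, and we follow the terminology of \cite{EGNO}.
Associativity constraints are suppressed. By $\dim$ we mean the Frobenius--Perron dimension.

\item $Z(\cC)$ is the Drinfeld center of $\cC$. For a fusion subcategory $\cE$ of a braided
fusion category, $\cE'$ is its centralizer. By $\langle U\rangle$ we denote the fusion subcategory
generated by an object $U$.

\item $\omega=e^{2\pi i/3}$ and $d=(3+\sqrt{21})/2$, so that $d^2=3d+3$.

\item $K=\Q(\omega,\sqrt d)$. The polynomial $x^4-3x^2-3$ is irreducible by Eisenstein's
criterion, and its roots are $\pm\sqrt d$ and $\pm\sqrt{-3}/\sqrt d$. So $K$ is its splitting field,
of degree $8$, with dihedral Galois group. The field $\Q(\sqrt d)$ has both real and non-real
embeddings. Hence it is contained in no CM field, and in no cyclotomic field.

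\item $\kappa\in\Aut(\C)$ is complex conjugation.
\end{itemize}

For a fusion category $\cC$ and $\sigma\in\Aut(\C)$ we use the following terms.

\begin{itemize}
\item A {\em $\sigma$-equivalence} is an additive monoidal equivalence $\Phi$ such that
$\Phi(\lambda f)=\sigma(\lambda)\Phi(f)$ for all morphisms $f$ and all $\lambda\in\C$.

\item $\cC^\sigma$ is the category $\cC$ with the action of scalars changed so that the identity
functor $\cC\to\cC^\sigma$ is a $\sigma$-equivalence. Thus $\cC^\sigma\simeq\cC$ if and only if
$\cC$ has a $\sigma$-autoequivalence. We write $\overline\cC=\cC^\kappa$.

\item $\Q(\cC)$ is the fixed field of the group of all $\sigma$ with $\cC^\sigma\simeq\cC$.

\item A {\em form} of $\cC$ over a subfield $k\subset\C$ is a $k$-linear monoidal category
$\cC_0$ such that $\cC_0\otimes_k\C$, completed with respect to direct sums and idempotents,
is monoidally equivalent to $\cC$. A form provides a $\sigma$-autoequivalence for each
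$\sigma\in\Aut(\C/k)$, so its existence implies that $\Q(\cC)\subset k$.
\end{itemize}

\section{The near-group category $\cN$ and its center}\label{sec:N}

\subsection{Izumi's category}

There is a unitary fusion category $\cN$ with simple objects $\one,g,g^{-1},X$ and fusion rules
\[
g^{\otimes 3}\simeq\one,\qquad g\otimes X\simeq X\otimes g\simeq X,\qquad
X\otimes X\simeq \one\oplus g\oplus g^{-1}\oplus X^{\oplus 3}.
\]
Thus $\dim X=d$ and $\dim\cN=3(d+2)$. Put $V=\Hom(X,X\otimes X)$. Composition identifies
$\Hom(X\otimes X,X)$ with the dual of $V$. Choose an isomorphism $l:g\otimes X\to X$ and
define
\[
\alpha: V\longrightarrow V,\qquad \alpha(T)=(l\otimes\Id_X)\circ(\Id_g\otimes T)\circ l^{-1}.
\]
This operator does not depend on $l$.

The category $\cN$ is constructed in \cite[\S 5]{Iz1}, see also \cite[\S 9]{Iz2}, from the
bicharacter $\omega^{jk}$ of $\Z/3$, the constant $c=e^{-\pi i/6}$ and the functions
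\begin{equation}\label{eq:ab}
a(k)=\omega^{k^2},\qquad b(0)=-\frac1d,\qquad
b(\pm1)=\omega\Bigl(\frac1{2d}\pm\frac{i\sqrt{3d}}6\Bigr).
\end{equation}
We need only the following part of Izumi's formulas. The space $V$ has a basis $T_k$,
$k\in\Z/3$, with dual basis $T_k^*$, such that
\begin{equation}\label{eq:izumi}
\begin{gathered}
\alpha(T_k)=\omega^kT_k,\\
T_j^*\circ(T_m^*\otimes\Id_X)\circ(\Id_X\otimes T_0)\circ T_k
=\delta_{j+m,k}\,a(j)\,b(-j)\,\Id_X.
\end{gathered}
\end{equation}
In Izumi's notation $X$ is an endomorphism $\rho$ of a Cuntz algebra, and the last composition
is $T_j^*T_m^*\rho(T_0)T_k$.

\subsection{The orientation of $\cN$}

Define numbers $\beta_k$, $k\in\Z/3$, by
\[
\beta_k\Id_X=T_k^*\circ(T_0^*\otimes\Id_X)\circ(\Id_X\otimes T_0)\circ T_k.
\]
Each basis vector occurs here together with its dual. So $\beta_k$ is unchanged if the $T_j$ are
rescaled independently of each other. By \eqref{eq:ab} and \eqref{eq:izumi} we have
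$\beta_k=a(k)b(-k)$, and
\begin{equation}\label{eq:beta}
\beta_{-1}-\beta_1=\omega^2\cdot\frac{i\sqrt{3d}}{3}=\frac{1-\omega}{3}\,\sqrt d .
\end{equation}

\begin{prop}\label{prop:N}
Let $\Psi$ be a $\sigma$-autoequivalence of $\cN$. If $\sigma(\omega)=\omega$ and
$\Psi(g)\simeq g$, then $\sigma$ is the identity on $K$.
\end{prop}

\pf Since $X$ is the only non-invertible simple object, we can choose an isomorphism
$\Psi(X)\simeq X$. Together with the monoidal structure of $\Psi$ it gives $\sigma$-semilinear
bijections $\psi$ of the spaces $\Hom(X^{\otimes m},X^{\otimes n})$, compatible with
compositions and tensor products. As $\Psi(g)\simeq g$ and $\alpha$ is independent of $l$, the
map $\psi:V\to V$ commutes with $\alpha$. The eigenvalues of $\alpha$ are distinct and fixed by
$\sigma$, so $\psi(T_k)$ is a multiple of $T_k$. Further, the $\psi(T_k^*)$ form the basis dual to
the $\psi(T_k)$. Applying $\psi$ to the definition of $\beta_k$, we get
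$\sigma(\beta_k)=\beta_k$. By \eqref{eq:beta}, $\sigma$ fixes $\sqrt d$. \qed

\begin{rem}
Replacing $g$ by $g^{-1}$ interchanges $\beta_1$ and $\beta_{-1}$, whose sum $\omega^2/d$ and
product $\omega/3$ are cyclotomic. So these invariants alone do not give a non-cyclotomic
field of moduli. \tri
\end{rem}

\subsection{Lagrangian algebras in the center}\label{subsec:center}

The center $Z(\cN)$ is computed in \cite[\S 6]{Iz1} and \cite[\S 4]{EvG}. It has three simple
objects of each of the dimensions $1$, $d+1$, $d+2$, and nine of dimension $d$. The invertible
objects are $\one,p,p^{-1}$, and the braiding of $p^{\pm1}$ with itself is a primitive cube root
of unity, which we denote by $\eta$.

Hence $\cP=\langle p\rangle$ is the modular category associated to the quadratic form
$\eta^{x^2}$ on $\Z/3$. By M\"uger's factorization theorem \cite{Mu},
\begin{equation}\label{eq:MP}
Z(\cN)\simeq\cM\boxtimes\cP,\qquad \cM=\cP'.
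\end{equation}
The simple objects of $\cM$ have dimensions $1,d,d,d,d+1,d+2$, and $\dim\cM=3(d+2)^2$.
Let $Y\in\cM$ be the simple object of dimension $d+1$. It is self-dual.

Objects of a symmetric fusion category have integer dimensions \cite[\S 9.9]{EGNO}. So a
symmetric fusion subcategory of $Z(\cN)$ lies in $\cP$, and is therefore trivial.

\begin{lemma}\label{lem:unique}
Up to isomorphism, $\cM$ contains at most one connected \'etale algebra of dimension $d+2$.
\end{lemma}

\pf Since $d$ is irrational, the list of dimensions shows that the underlying object of such an
algebra is $\one\oplus Y$.

We first check that $\dim_\C\Hom(Y\otimes Y,Y)\le1$. The image of $Y$ in $\cN$ has dimension
$d+1$, so it is the sum of $X$ and an invertible object. Being self-dual, it is $\one\oplus X$.
Therefore the image of $Y\otimes Y$ contains $\one$ exactly twice. The summand $\one$ of
$Y\otimes Y$ accounts for one copy, and each summand $Y$ accounts for another. This proves the
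bound.

The multiplication on $\one\oplus Y$ is given by two morphisms $\mu_0:Y\otimes Y\to\one$ and
$\mu_1:Y\otimes Y\to Y$. Here $\mu_0$ is a nondegenerate pairing, see \S\ref{subsec:etale}, and
by rescaling $Y$ we can make it equal to a fixed one. Write $\mu_1=s\nu$, where $s\in\C$ and
$\nu$ is a fixed morphism spanning $\Hom(Y\otimes Y,Y)$. Associativity gives
\[
\mu_0\otimes\Id_Y-\Id_Y\otimes\mu_0
=s^2\bigl(\nu\circ(\Id_Y\otimes\nu)-\nu\circ(\nu\otimes\Id_Y)\bigr).
\]
The left hand side is nonzero: otherwise, by duality, the identity of $Y\otimes Y$ would factor
through $\one$. So $s$ is determined up to sign. The two signs are interchanged by the
automorphism $-\Id_Y$, which preserves $\mu_0$. \qed

\begin{prop}\label{prop:lagr-N}
For every Lagrangian algebra $L$ in $Z(\cN)$ there is a tensor equivalence
$Z(\cN)_L\simeq\cN$. It takes the free module $p\otimes L$ to $g$ or to $g^{-1}$.
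\end{prop}

\pf By \eqref{eq:MP} and \S\ref{subsec:etale}(E4), the algebra $L$ is given by connected \'etale
algebras $A_1\in\cM$, $A_2\in\cP$ and a braided equivalence
$\phi:\cM^0_{A_1}\to(\cP^0_{A_2})^{\rm rev}$. The objects $p^{\pm1}$ have nontrivial twist, so
$A_2=\one$. Then $\dim\cM/(\dim A_1)^2=3$, i.e., $\dim A_1=d+2$, and $A_1$ is unique by Lemma
\ref{lem:unique}. Two choices of $\phi$ differ by a braided autoequivalence of $\cP$. So braided
autoequivalences of $Z(\cN)$ permute the isomorphism classes of Lagrangian algebras
transitively. One of these algebras has module category $\cN$, hence all of them do.

The object $p\otimes L$ is invertible. It is not the unit, since $L$ has trivial twist and so
$\Hom(p,L)=0$. \qed

\begin{cor}\label{cor:ZN}
Let $\Phi$ be a braided $\sigma$-autoequivalence of $Z(\cN)$.

(a) We have $\Phi(p)\simeq p^{\pm1}$ and $\sigma(\omega)=\omega$.

(b) If $\Phi(p)\simeq p$ and $\Phi(L)\simeq L$ as algebras for some Lagrangian algebra $L$, then
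$\sigma$ is the identity on $K$.
\end{cor}

\pf (a) The object $\Phi(p)$ is invertible and nontrivial. Its braiding with itself is
$\sigma(\eta)$, and is also $\eta$.

(b) The functor $\Phi$ induces a $\sigma$-autoequivalence of $Z(\cN)_L$ preserving the class
of $p\otimes L$. By Proposition \ref{prop:lagr-N} this gives a $\sigma$-autoequivalence of $\cN$
preserving the class of $g$. Now apply (a) and Proposition \ref{prop:N}. \qed

\section{The modular category $\cZ(G)$}\label{sec:Z}

\subsection{Oriented groups}\label{subsec:groups}

We consider two conditions on a finite group $G$:
\begin{itemize}
\item[(G1)] The group $\Hom(G,\C^*)$ has order $3$, and $\Aut(G)$ acts on it trivially.
\item[(G2)] $G$ has no nontrivial abelian normal subgroup.
\end{itemize}
From now on $G$ satisfies (G1), and $\chi$ is a fixed nontrivial element of $\Hom(G,\C^*)$.

\begin{exas}\label{ex:groups}
(a) The group $G=\Aut(SL_2(\mathbb F_8))=SL_2(\mathbb F_8)\rtimes\Z/3$, of order $1512$,
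satisfies both conditions. Indeed, it is the automorphism group of a non-abelian simple group.
So its automorphisms are inner, and each nontrivial normal subgroup contains
$SL_2(\mathbb F_8)$.

(b) The non-abelian group $\Z/7\rtimes\Z/3$ satisfies (G1), because the two generators of the
quotient $\Z/3$ act on $\Z/7$ by the different scalars $2$ and $4$. It does not satisfy (G2). \tri
\end{exas}

\subsection{The construction}

We use the operation $\red$ of condensing a Tannakian subcategory, recalled in
\S\ref{subsec:cond}.

Choose $\xi\in\C$ with $\xi^9=\eta$. It is a primitive $27$th root of unity. Let $\cQ$ be the
pointed modular category associated to the quadratic form $\xi^{x^2}$ on $\Z/27$, with simple
objects $[x]$. The double braiding of $[x]$ and $[y]$ is $\xi^{2xy}$. So $\langle[9]\rangle$ is
Tannakian, its centralizer is $\langle[3]\rangle$, and
\begin{equation}\label{eq:Q}
\cQ\red\langle[9]\rangle\simeq\cP,\qquad [3]\mapsto p .
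\end{equation}

The center $Z(\Vect_G)$ consists of $G$-graded representations $U=\bigoplus_{h\in G}U_h$ such
that $\gamma U_h=U_{\gamma h\gamma^{-1}}$. Those supported at the unit form the subcategory
$\Rep(G)$, which is its own centralizer. Put
\[
\cY=\cM\boxtimes\cQ\boxtimes Z(\Vect_G),\qquad t=\one\boxtimes[9]\boxtimes\chi^{-1}.
\]
We regard the three factors as subcategories of $\cY$. The object $t$ has order $3$ and lies in the
Tannakian subcategory $\langle[9]\rangle\boxtimes\Rep(G)$. We define
\begin{equation}
\cZ(G)=\cY\red\langle t\rangle,
\end{equation}
and denote by $\Pi:\langle t\rangle'\to\cZ(G)$ the condensation functor. All three factors of
$\cY$ are unitary modular categories, hence so is $\cZ(G)$. Let
\[
\cE=\Pi(\Rep(G)),\qquad u=\Pi([3]).
\]

\begin{prop}\label{prop:Z}
(a) The functor $\Pi$ takes simple objects to simple objects, and every simple object of
$\cZ(G)$ is obtained in this way. It identifies $\Rep(G)$ with $\cE$.

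(b) The object $u$ is invertible, lies in $\cE'$ and satisfies $u^{\otimes3}\simeq\chi$.

(c) There is a braided equivalence $\cZ(G)\red\cE\simeq Z(\cN)$ under which the condensation
functor $F:\cE'\to Z(\cN)$ takes $u$ to $p$.

(d) There is a Lagrangian algebra $L_G$ in $\cZ(G)$ containing the regular algebra of $\cE$.
\end{prop}

\pf (a) We have
\[
\Hom(\Pi(U),\Pi(U'))=\bigoplus_{j\in\Z/3}\Hom(U,t^{\otimes j}\otimes U').
\]
Tensoring with $t$ fixes no simple object, since it shifts the $\cQ$-component by $9$. So $\Pi$
preserves simplicity, and it is fully faithful on $\Rep(G)$. Every simple object of $\cZ(G)$ is a
summand of the image of a simple object, hence is such an image.

(b) The object $[3]$ centralizes $[9]$ and $\Rep(G)$. Further,
$[3]^{\otimes3}\simeq t\otimes\chi$ and $\Pi(t)\simeq\one$.

(c) The category $\langle[9]\rangle\boxtimes\Rep(G)$ is generated by $t$ and $\Rep(G)$, so its image
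under $\Pi$ is $\cE$. Condensing in stages and using \eqref{eq:Q} and \eqref{eq:MP}, we get
\[
\cZ(G)\red\cE\simeq\cY\red\bigl(\langle[9]\rangle\boxtimes\Rep(G)\bigr)
\simeq\cM\boxtimes\cP\boxtimes\Vect\simeq Z(\cN).
\]

(d) Take any Lagrangian algebra in $Z(\cN)$ and regard it, by (c) and
\S\ref{subsec:etale}(E1), as an algebra in $\cZ(G)$. \qed

\medskip

We fix $L_G$ and put
\begin{equation}\label{eq:D}
\cD(G)=\cZ(G)_{L_G}.
\end{equation}
By \S\ref{subsec:etale}(E2) and (E3), this is a unitary fusion category with center $\cZ(G)$. Its
dimension is $3(d+2)|G|$.

\subsection{Symmetric subcategories}

\begin{prop}\label{prop:symm}
If $G$ satisfies (G2), then every symmetric fusion subcategory of $\cZ(G)$ is contained in $\cE$.
\end{prop}

\pf Let $\cS$ be such a subcategory. By Proposition \ref{prop:Z}(a), its simple objects have the
form $\Pi(M\boxtimes[x]\boxtimes U)$ with $M$ and $U$ simple. Their dimensions are integers, so
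$M=\one$.

Let $\Pi([x]\boxtimes U)$ and $\Pi([x']\boxtimes U')$ be two of them, possibly equal. The functor
$\Pi$ is faithful and braided, so the double braiding of $U$ and $U'$ is the scalar
$\xi^{-2xx'}$. On the other hand, it takes $U_h\otimes U'_{h'}$ into $U\otimes U'_{hh'h^{-1}}$. Hence
every element of the support of $U$ commutes with every element of the support of $U'$.

It follows that the supports of all the $U$ which occur generate an abelian normal subgroup of
$G$. By (G2), each $U$ lies in $\Rep(G)$. Taking the two objects equal, we now get
$\xi^{2x^2}=1$, i.e., $x=9j$ for some $j$. Therefore
$\Pi([x]\boxtimes U)\simeq\Pi(\chi^j\otimes U)$ belongs to $\cE$. \qed

\section{The fields of moduli}\label{sec:moduli}

\subsection{The main statement}

\begin{theorem}\label{thm:main}
Let $G$ satisfy (G1) and (G2), for example $G=\Aut(SL_2(\mathbb F_8))$. Then
$K\subset\Q(\cC)$ for every fusion category $\cC$ Morita equivalent to the unitary fusion
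category $\cD(G)$. In particular, no such $\cC$ has a form over a cyclotomic field or over a CM
field.
\end{theorem}

We prove this in \S\ref{subsec:end}, after comparing the two orientations.

\subsection{Comparison of orientations}

The next statement uses only (G1).

\begin{prop}\label{prop:compare}
Let $L$ be a Lagrangian algebra in $\cZ(G)$, and let $\Phi$ be a braided
$\sigma$-autoequivalence of $\cZ(G)$ such that $\Phi(\cE)=\cE$ and $\Phi(L)\simeq L$ as algebras.
Then $\sigma$ is the identity on $K$.
\end{prop}

\pf By Propositions \ref{prop:Z}(c) and \ref{prop:descent}, there are a braided
$\sigma$-autoequivalence $\Phi_0$ of $Z(\cN)$ and a Lagrangian algebra $L_0$ in $Z(\cN)$ such that
\begin{equation}\label{eq:Phi0}
\Phi_0\circ F\simeq F\circ\Phi|_{\cE'},\qquad \Phi_0(L_0)\simeq L_0.
\end{equation}
By Corollary \ref{cor:ZN}(a), we have $\sigma(\omega)=\omega$ and
$\Phi_0(p)\simeq p^{\varepsilon}$ with $\varepsilon=\pm1$. By part (b) of the same corollary it
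is enough to prove that $\varepsilon=1$.

We first show that
\begin{equation}\label{eq:chi}
\Phi(\chi)\simeq\chi .
\end{equation}
Applying $\sigma$ to the matrix entries of representations defines a symmetric
$\sigma$-autoequivalence $\Sigma$ of $\Rep(G)$. It fixes $\chi$, because
$\sigma(\omega)=\omega$. The functor $\Sigma^{-1}\circ\Phi|_\cE$ is a $\C$-linear symmetric
autoequivalence of $\Rep(G)$. By uniqueness of the fiber functor \cite[\S 9.9]{EGNO}, it is
induced by an automorphism of $G$. So it fixes $\chi$ by (G1), and \eqref{eq:chi} follows.

Next, \eqref{eq:Phi0} gives $F(\Phi(u))\simeq p^\varepsilon\simeq F(u^\varepsilon)$. An invertible
object of $\cE'$ whose image under $F$ is trivial is a character of $G$. Hence
$\Phi(u)\simeq u^\varepsilon\otimes\lambda$ for a character $\lambda$, and $\lambda^3=1$ by (G1).
Taking third powers and using Proposition \ref{prop:Z}(b), we find
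\[
\Phi(\chi)\simeq\Phi(u)^{\otimes3}\simeq\chi^{\varepsilon}.
\]
Together with \eqref{eq:chi} this gives $\varepsilon=1$. \qed

\subsection{End of the proof and complements}\label{subsec:end}

\noindent{\sl Proof of Theorem \ref{thm:main}:}
Since $\cC$ is Morita equivalent to $\cD(G)$, we can identify $Z(\cC)$ with $\cZ(G)$. Let $I$ be
the right adjoint of the forgetful functor $Z(\cC)\to\cC$, so that $L=I(\one)$ is a Lagrangian
algebra.

Suppose that $\cC$ has a $\sigma$-autoequivalence. It induces a braided
$\sigma$-autoequivalence $\Phi$ of $Z(\cC)$, compatible with the forgetful functor. Hence
$\Phi(L)\simeq L$ as algebras. By Proposition \ref{prop:symm}, the category $\cE$ is the largest
symmetric fusion subcategory of $\cZ(G)$, so $\Phi(\cE)=\cE$. Proposition \ref{prop:compare}
shows that $\sigma$ is the identity on $K$. Thus $K\subset\Q(\cC)$. The last assertion follows
from the properties of $K$ and of forms recorded in Section \ref{sec:notation}. \qed

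\begin{cor}
The group of permutations induced by $\Aut(\C)$ on the set of equivalence classes of fusion
categories surjects onto the dihedral group ${\rm Gal}(K/\Q)$. Complex conjugation is not
central in it.
\end{cor}

\pf An automorphism acting trivially preserves the class of $\cD(G)$, so it is the identity on
$K$. The image of $\kappa$ in ${\rm Gal}(K/\Q)$ is not central, since its fixed field
$\Q(\sqrt d)$ is not normal. \qed

\medskip

If one wants a single category rather than a Morita class, a smaller group suffices.

\begin{prop}
For every $G$ satisfying (G1), for example for the non-abelian group of order $21$, we have
$K\subset\Q(\cD(G))$.
\end{prop}

\pf Let $\cS\subset\cZ(G)$ consist of the objects whose image in $\cD(G)$ is a multiple of
$\one$. It is a symmetric fusion subcategory, since a half-braiding evaluated on a multiple of
$\one$ is trivial. It contains $\cE$, since $L_G$ contains the regular algebra of $\cE$.
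Therefore $\cS\subset\cE'$, and $F(\cS)$ generates a symmetric subcategory of $Z(\cN)$. The
latter is trivial by \S\ref{subsec:center}, so $\cS=\cE$.

By its definition, $\cS$ is preserved by the functor induced by any $\sigma$-autoequivalence of
$\cD(G)$. We conclude by Proposition \ref{prop:compare}, as above. \qed

\begin{rem}
Let $W$ be the sum of the simple objects of $\cD(G)$. The alternating tensor products of $W$ and
$W^*$ define a subfactor planar algebra of finite depth with even part $\cD(G)$. A form of this
planar algebra gives a form of $\cD(G)$. So, unlike the planar algebras considered in \cite{MS},
it is not defined over any cyclotomic or CM field. \tri
\end{rem}

\section{Reflections and Hermitian structures}\label{sec:refl}

\subsection{Reflections}

By a {\em reflection} of a fusion category $\cC$ we mean a $\kappa$-equivalence
$\cC\to\cC^{\rm op}$, where $\cC^{\rm op}$ has reversed morphisms and the same tensor product.
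So a reflection exists if and only if $\overline\cC\simeq\cC^{\rm op}$. A Hermitian structure is in
particular a reflection which is the identity on objects. This is the only property of Hermitian
structures that we use.

Fix $\tau\in\Aut(\C)$ with $\tau(\sqrt{21})=-\sqrt{21}$. Unitary fusion categories are
spherical, hence so are their Galois conjugates $\cN^\tau$ and $\cD(G)^\tau$.

\begin{theorem}\label{thm:refl}
(a) The spherical fusion category $\cN^\tau$, of rank $4$, is not Morita equivalent to any
category with a Hermitian structure.

(b) Let $G$ satisfy (G1) and (G2). Then the spherical fusion category $\cD(G)^\tau$ is not
Morita equivalent to any category with a reflection.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:refl}}

Put $\sigma=\kappa\tau^{-1}\kappa\tau$. It is a commutator, so $\sigma(\omega)=\omega$. Since
$\tau(d)=(3-\sqrt{21})/2$ is negative, the number $\tau(\sqrt d)$ is purely imaginary. Therefore
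\begin{equation}\label{eq:sign}
\sigma(\sqrt d)=-\sqrt d .
\end{equation}

Let $\cC$ be a unitary fusion category, and suppose that $\cC^\tau$ has a reflection $r$. Viewed
on $\cC$, the functor $r$ is contravariant and $\tau^{-1}\kappa\tau$-semilinear. Composing it with
the adjoint operation of $\cC$, we obtain a $\sigma$-autoequivalence of $\cC$ which acts on
objects in the same way as $r$.

(a) By Proposition \ref{prop:lagr-N} and \S\ref{subsec:etale}(E2), each category Morita equivalent
to $\cN$ is equivalent to $\cN$. The same is then true for $\cN^\tau$. A Hermitian structure on
$\cN^\tau$ would give a $\sigma$-autoequivalence of $\cN$ fixing $g$. By Proposition \ref{prop:N},
this contradicts \eqref{eq:sign}.

(b) A category Morita equivalent to $\cD(G)^\tau$ has the form $\cC^\tau$, where
$\cC=\cZ(G)_L$ for a Lagrangian algebra $L$. The category $\cC$ is unitary by
\S\ref{subsec:etale}(E3). A reflection of $\cC^\tau$ would give a $\sigma$-autoequivalence of $\cC$.
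By Theorem \ref{thm:main}, this again contradicts \eqref{eq:sign}. \qed

\appendix

\section{Condensation and descent}

In this appendix $\cZ$ is a unitary modular category. We recall that the center of a unitary
fusion category is of this kind \cite{Ga}.

\subsection{\'Etale algebras}\label{subsec:etale}

An algebra $A$ in $\cZ$ is {\em \'etale} if it is commutative and separable, and {\em connected}
if $\Hom(\one,A)=\C$. A connected \'etale algebra is {\em Lagrangian} if $(\dim A)^2=\dim\cZ$.
We write $\cZ_A$ for the category of $A$-modules and $\cZ_A^0$ for the subcategory of local
modules. The following facts are known.

\begin{itemize}
\item[(E1)] \cite[\S 3]{DMNO} An \'etale algebra $A$ is a direct sum of connected ones, indexed by
the minimal idempotents of the semisimple commutative algebra $\Hom(\one,A)$. If $A$ is
connected, then the pairing $A\otimes A\to A\to\one$ is nondegenerate, $\cZ_A$ is a fusion
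category, and $\cZ_A^0$ is a nondegenerate braided fusion category of dimension
$\dim\cZ/(\dim A)^2$. A connected \'etale algebra in $\cZ_A^0$ is the same as a connected \'etale
algebra in $\cZ$ containing $A$, and it has the same local modules in both senses.

\item[(E2)] \cite[\S 4]{DMNO}, \cite[Th.\ 3.1]{ENO2} If $L$ is Lagrangian, then
$Z(\cZ_L)\simeq\cZ$, the forgetful functor being $U\mapsto U\otimes L$. For a fusion category
$\cC$, the algebra $I(\one)$ in $Z(\cC)$ is Lagrangian, and its module category is $\cC$. Two
fusion categories are Morita equivalent if and only if their centers are braided equivalent.

\item[(E3)] \cite{CGGH} A connected \'etale algebra $A$ in $\cZ$ is isomorphic to a Q-system.
Consequently its twist is trivial, and the categories $\cZ_A$ and $\cZ_A^0$ are unitary.
Conversely \cite{KO}, a connected commutative algebra in $\cZ$ with trivial twist, for which the
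pairing in (E1) is nondegenerate, is \'etale.

\item[(E4)] \cite[\S 3]{DNO} Every Lagrangian algebra in a product $\cZ_1\boxtimes\cZ_2$ is
obtained from connected \'etale algebras $A_i\in\cZ_i$ and a braided equivalence
$\phi:(\cZ_1)^0_{A_1}\to((\cZ_2)^0_{A_2})^{\rm rev}$. It is the canonical algebra
$\bigoplus_U U\boxtimes\phi(U)^*$, with $U$ running over the simple local $A_1$-modules.
\end{itemize}

\subsection{Condensation of a Tannakian subcategory}\label{subsec:cond}

We refer to \cite[\S 4]{DGNO} for the following. Let $\cE\simeq\Rep(G)$ be a Tannakian
subcategory of $\cZ$, where $G$ is now any finite group. Its {\em regular algebra} $R$ is the
algebra of functions on $G$. Up to isomorphism, it is the only connected \'etale algebra in $\cE$
of dimension $|G|$. We put
\[
\cZ\red\cE=\cZ_R^0.
\]
This is the category of $R$-modules in $\cE'$, and its dimension is $\dim\cZ/|G|^2$. The
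{\em condensation functor}
\[
F:\cE'\longrightarrow\cZ\red\cE,\qquad U\mapsto U\otimes R,
\]
is braided and faithful, and every simple object is a summand of some $F(U)$.

The group $G$ acts on $\cZ\red\cE$ by $\C$-linear braided autoequivalences $\gamma_*$. The
category $\cE'$ is identified with the category of equivariant objects, and $F$ with the
forgetful functor. In particular, $\gamma_*\circ F\simeq F$, and $F(U)$ is a multiple of $\one$ if
and only if $U\in\cE$. By (E1), condensation can be carried out in stages.

\subsection{Reduction of Lagrangian algebras}

For an algebra $L$ and a fusion subcategory $\cS$ we denote by $L\cap\cS$ the largest subobject
of $L$ lying in $\cS$. It is a subalgebra.

\begin{prop}\label{prop:reduction}
Let $L$ be a Lagrangian algebra in $\cZ$. Then $F(L\cap\cE')$ is a direct sum of Lagrangian
algebras $L_1,\dots,L_m$ in $\cZ\red\cE$. For any $i,j$ there is $\gamma\in G$ such that
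$\gamma_*(L_i)\simeq L_j$ as algebras.
\end{prop}

\pf Put $B=L\cap\cE'$. The pairing of (E1) matches each isotypic component of $L$ with the dual
one, so it is nondegenerate on $B$. By (E3), the algebra $B$ is \'etale, and hence so is $F(B)$.
Let $L_1,\dots,L_m$ be its connected summands. Then
\[
m=\dim_\C\Hom(\one,B\otimes R)=\dim(L\cap\cE).
\]
The algebra $F(B)$ is $G$-equivariant. The invariants of $G$ in $\Hom(\one,F(B))=\C^m$ are
$\Hom(\one,B)=\C$. So $G$ permutes the $L_i$ transitively, and each of them has dimension
$(\dim B)/m$.

It remains to find $\dim B$. Let $(s_{UW})$ be the unnormalized $S$-matrix of $\cZ$, and let $n_W$
be the multiplicity of a simple object $W$ in $L$. We use the modular invariance of $L$, see
\cite{KR}, and the orthogonality relation of \cite[\S 2]{Mu}:
\[
\sum_{W\in\Irr\cZ}s_{UW}\,n_W=n_U\dim L,\qquad
\sum_{U\in\Irr\cE}s_{UW}\dim U=
\begin{cases}|G|\dim W,& W\in\cE',\\ 0,& W\notin\cE'.\end{cases}
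\]
Multiplying the first identity by $\dim U$ and summing over $U\in\Irr\cE$, we get
$|G|\dim B=m\dim L$. Hence
\[
(\dim L_i)^2=(\dim L)^2/|G|^2=\dim(\cZ\red\cE). \qed
\]

\subsection{Descent of semilinear equivalences}

\begin{prop}\label{prop:descent}
Let $L$ be a Lagrangian algebra in $\cZ$, and let $\Phi$ be a braided $\sigma$-autoequivalence
of $\cZ$ such that $\Phi(\cE)=\cE$ and $\Phi(L)\simeq L$ as algebras. Then there are a braided
$\sigma$-autoequivalence $\Phi_0$ of $\cZ\red\cE$ and a Lagrangian algebra $L_0$ in $\cZ\red\cE$
such that $\Phi_0\circ F\simeq F\circ\Phi|_{\cE'}$ and $\Phi_0(L_0)\simeq L_0$ as algebras.
\end{prop}

\pf The functor $\Phi$ preserves $\cE'$, and $\Phi(R)\simeq R$ by the characterization of $R$ in
\S\ref{subsec:cond}. After choosing such an isomorphism of algebras, we can apply $\Phi$ to
$R$-modules in $\cE'$. This gives a braided $\sigma$-autoequivalence $\Phi_1$ of $\cZ\red\cE$
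with a monoidal isomorphism $\Phi_1\circ F\simeq F\circ\Phi|_{\cE'}$.

Since $\Phi$ preserves the algebra $L\cap\cE'$, the functor $\Phi_1$ preserves the algebra
$F(L\cap\cE')=L_1\oplus\dots\oplus L_m$. So $\Phi_1(L_1)\simeq L_i$ for some $i$. By Proposition
\ref{prop:reduction}, there is $\gamma\in G$ with $\gamma_*(L_i)\simeq L_1$. As
$\gamma_*\circ F\simeq F$, we can take $\Phi_0=\gamma_*\circ\Phi_1$ and $L_0=L_1$. \qed

\end{document}
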